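\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bbI}{\mathbb{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\let\epsilon\varepsilon
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\begin{document}
\title{L\'epingle's inequality at the critical exponent}
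\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Banach space has martingale cotype $\rho>2$ if and only if L\'epingle's inequality holds in it with variation exponent exactly $\rho$. This upgrades the jump inequality of Mirek, Stein, and Zorin-Kranich to a strong variational estimate. In cotype $2$, where the $2$-variation is unbounded, we find the optimal symmetric sequence space in which the increments can be measured. It follows that the supremum in the jump inequality can be taken inside the $L^p$ norm, and that the constant in L\'epingle's inequality grows like $\sqrt{\log(1/(r-2))}$ as $r\to2$.
\end{abstract}
\maketitle

\section{Introduction}
L\'epingle \cite{Lep76} proved that the $r$-variation of a scalar martingale is controlled in $L^p$ by the martingale itself whenever $r>2$. Pisier and Xu \cite[Theorem 4.2]{PX88} reached the same conclusion in Banach spaces of martingale cotype $\rho$, provided that $r>\rho$. In this article we determine what is true at $r=\rho$.

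Let $B\ne\{0\}$ be a Banach space, regarded as a real space, and let $\bbI$ be a finite totally ordered set. No constant below depends on $\bbI$, so countable index sets are reached by monotone convergence. Martingales $f=(f_t)_{t\in\bbI}$ are defined on measure spaces that are $\sigma$-finite on each $\sigma$-algebra of the filtration, and $f_\star:=\max_t\norm{f_t}$. For $\rho\in[2,\infty)$ let $A_{\rho,B}\in[1,\infty]$ be the least constant such that
\begin{equation}\label{eq:cotype}
\sum_{n=1}^N\E\norm{f_n-f_{n-1}}^\rho\le A_{\rho,B}^\rho\,\E\norm{f_N}^\rho
\end{equation}
for all $B$-valued martingales. The space $B$ has \emph{martingale cotype $\rho$} if $A_{\rho,B}<\infty$.

For a finitely supported real sequence $x$ let $x_1^*\ge x_2^*\ge\dotsb$ be the decreasing rearrangement of $(\abs{x_j})_j$, and let $\cN_\lambda(x):=\#\{j:\abs{x_j}\ge\lambda\}$. A \emph{symmetric gauge} is a non-negative, positively homogeneous functional $\norm\cdot_E$ on such sequences with $\norm x_E\le\norm y_E$ whenever $x^*\le y^*$. The \emph{$E$-variation} and the \emph{jump counting function} of $f:\bbI\to B$ are
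\begin{align*}
V^E(f)&:=\sup_{t_0<\dots<t_J}\norm[\big]{(\norm{f_{t_j}-f_{t_{j-1}}})_{j=1}^J}_E,\\
N_\lambda(f)&:=\sup_{t_0<\dots<t_J}\cN_\lambda\big((\norm{f_{t_j}-f_{t_{j-1}}})_{j=1}^J\big).
\end{align*}
We abbreviate $V^r:=V^{\ell^r}$.

The strongest estimate at the critical exponent that we know of is the jump inequality of Mirek, Stein, and Zorin-Kranich \cite[Theorem 1.3]{MSZ20}: if $B$ has martingale cotype $\rho$ and $1<p<\infty$, then
\begin{equation}\label{eq:MSZ}
\sup_{\lambda>0}\norm{\lambda N_\lambda(f)^{1/\rho}}_{L^p}\lesssim_{p,\rho,B}\sup_t\norm{f_t}_{L^p(B)}.
\end{equation}
Its scalar case goes back to \cite{PX88} and \cite{Bou89}; see \cite{JSW08} for its role in harmonic analysis and \cite{LMWW26} for a recent operator-theoretic proof on $L^2$. Since
\[
\sup_{\lambda>0}\norm{\lambda N_\lambda(f)^{1/\rho}}_{L^p}\le\norm[\Big]{\sup_{\lambda>0}\lambda N_\lambda(f)^{1/\rho}}_{L^p}\le\norm{V^\rho(f)}_{L^p},
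\]
there are two successively stronger inequalities that one can ask for. Our results are as follows.
\begin{enumerate}
\item For $\rho>2$ the stronger one holds (Theorem~\ref{thm:main}).
\item For $\rho=2$ the weaker one holds, as part of an estimate for the variation in a sequence space $\Lambda$ lying between $\ell^2$ and $\ell^{2,\infty}$ (Theorem~\ref{thm:two} and Corollary~\ref{cor:two}).
\item The sequence spaces and the order of the constants are optimal (Theorem~\ref{thm:sharp}).
\item The estimates pass to doubly stochastic operators and to averages over balls (Theorem~\ref{thm:appl}).
\end{enumerate}

We now give the precise statements. For $\rho>2$ put
\[
\Gamma_\rho:=\log\frac{e\rho}{\rho-2}\ge1.
\]
\begin{theorem}\label{thm:main}
Let $B$ have martingale cotype $\rho\in(2,\infty)$. Then every $B$-valued martingale satisfies
\begin{align*}
\norm{V^\rho(f)}_{L^p}&\lesssim p^{1/\rho}\,\Gamma_\rho^{1/2}A_{\rho,B}\norm{f_\star}_{L^p},\qquad1\le p<\infty,\\
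\norm{V^\rho(f)}_{L^{1,\infty}}&\lesssim\Gamma_\rho^{1/2}A_{\rho,B}\sup_t\norm{f_t}_{L^1(B)},
\end{align*}
with absolute implicit constants.
\end{theorem}
By Doob's inequality the case $p=\rho$ gives back \eqref{eq:cotype}, so the theorem characterizes martingale cotype $\rho>2$. For $B=L^\rho$ and $p=\rho$ the boundedness of $V^\rho$ follows from the scalar inequality and Fubini's theorem, but a general space offers no such reduction. The difficulty is that a partition realizing $V^\rho(f)$ does not consist of stopping times. We enlarge the filtration so that it announces, at the start of each stopping interval, whether that interval will be used. This changes the martingale. However, the effect of a coarse-scale announcement at a fine scale is governed by a \emph{scalar} martingale, and it is summable over the scales when $\rho>2$.

For $\rho=2$ the $2$-variation is unbounded even if $B=\R$, see \cite{Tay72,Qia98}. To state the substitute, let $\phi(b):=b/\log(e+1/b)$ and
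\begin{equation}\label{eq:Lambda}
\norm x_\Lambda:=\inf\Big\{u>0:\int_0^\infty\phi\Big(\frac{\lambda^2\cN_\lambda(x)}{u^2}\Big)\frac{d\lambda}\lambda\le1\Big\}.
\end{equation}
Without the logarithm this would be a multiple of the $\ell^2$ norm.

\begin{theorem}\label{thm:two}
Let $B$ have martingale cotype $2$. Then every $B$-valued martingale satisfies
\begin{align*}
\norm{V^\Lambda(f)}_{L^p}&\lesssim p^{1/2}A_{2,B}\norm{f_\star}_{L^p},\qquad1\le p<\infty,\\
\norm{V^\Lambda(f)}_{L^{1,\infty}}&\lesssim A_{2,B}\sup_t\norm{f_t}_{L^1(B)}.
\end{align*}
\end{theorem}

\begin{corollary}\label{cor:two}
Let $\Theta(t):=t^2/\log\log(e^e+1/t)$. In Theorem~\ref{thm:two} one can replace $V^\Lambda(f)$ by each of
\[
\sup_{\lambda>0}\lambda N_\lambda(f)^{1/2},\qquad\sup_{r>2}\Gamma_r^{-1/2}V^r(f),\qquad V^{\ell^\Theta}(f).
\]
\end{corollary}
Zorin-Kranich \cite{ZK20} obtained the constant $\sqrt{r/(r-2)}$ in the scalar $r$-variation estimate, and Young functions that behave like $t^2/\log^{1+\epsilon}(1/t)$ near $0$. He deduced from \cite{Qia98} that the constant grows at least like $\Gamma_r^{1/2}$, and suggested that $\Theta$, the function from Taylor's theorem on Brownian paths \cite{Tay72}, might be admissible for martingales. Corollary~\ref{cor:two} confirms this and matches the lower bound. The scale-uniform estimate behind Theorem~\ref{thm:two} is related to the Besov--Orlicz regularity of Brownian motion \cite{Cie93} and of stochastic integrals in $2$-smooth spaces \cite{OV20}. We use neither these results nor an embedding in Brownian motion.

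\begin{theorem}\label{thm:sharp}
Let $E$ be a symmetric gauge such that $\norm{V^E(f)}_{L^{1,\infty}}\le K$ for all real martingales on probability spaces with $f_\star\le1$. Then $\norm x_E\lesssim K\norm x_\Lambda$ for all $x$.

Moreover, for all $\rho>2$ and $1\le p<\infty$ there is such a martingale with $\norm{V^\rho(f)}_{L^p}\gtrsim p^{1/\rho}\Gamma_\rho^{1/2}$.
\end{theorem}
Thus, in any space of martingale cotype $2$, the $E$-variation is bounded if and only if $\norm\cdot_E\lesssim_E\norm\cdot_\Lambda$. Since $A_{\rho,\R}\le2$, the constant in Theorem~\ref{thm:main} has the right order in $p$ and $\rho$ simultaneously. The space $\ell^\rho$ in that theorem cannot be improved either: if $B=\ell^\rho$ and $f_n=\sum_{j\le n}\pm x_je_j$ with independent signs, then $V^E(f)\ge\norm x_E$ and $f_\star=\norm x_{\ell^\rho}$.

From now on we write $E_\rho:=\ell^\rho$ for $\rho>2$ and $E_2:=\Lambda$.
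\begin{theorem}\label{thm:appl}
Let $B$ have martingale cotype $\rho\in[2,\infty)$, and let $1<p<\infty$.
\begin{enumerate}
\item Let $Q$ be a doubly stochastic operator on a $\sigma$-finite measure space $X$, that is, a positive contraction of $L^1(X)$ and $L^\infty(X)$ with $Q\one=Q^*\one=\one$. Then
\[
\norm{V^{E_\rho}((Q^*)^nQ^nf:n\in\N)}_{L^p(X)}\lesssim_{p,\rho,B}\norm f_{L^p(X;B)}.
\]
\item Let $\cA_tf(x)$ be the average of $f:\R^d\to B$ over the ball with center $x$ and radius $t$. Then
\[
\norm{V^{E_\rho}(\cA_tf:t>0)}_{L^p(\R^d)}\lesssim_{p,\rho,B,d}\norm f_{L^p(\R^d;B)}.
\]
\end{enumerate}
\end{theorem}
Part (1) strengthens \cite[Theorem 1.5]{MSZ20}. Part (2) was known for $V^r$ with $r>\rho$ \cite[Theorem 2.1]{HM17}. Hong, Liu, and Ma \cite[Theorem 1.1]{HLM19} showed, for $d=1$, that the $V^\rho$ estimate for averages forces martingale cotype $\rho$. For $\rho>2$ the two properties are therefore equivalent.

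Implicit constants in $\lesssim$ and $\simeq$, and constants denoted by $c,C,C'$, are absolute unless a subscript says otherwise. We write $\N=\{0,1,\dots\}$ and $df_n=f_n-f_{n-1}$. For an increasing function $\Phi$ we put $\norm x_{\ell^\Phi}:=\inf\{u>0:\sum_j\Phi(\abs{x_j}/u)\le1\}$. A \emph{finite martingale} is a martingale $(f_n,\cF_n)_{n=0}^N$ on a finite probability space.

\section{Variation seminorms: abstract theory}
\subsection{The space $\Lambda$}
The function $\phi$ is increasing, and it is convex because $1/\log(e+u)$ is convex in $u$. As $\phi(0)=0$, it is also superadditive. The function $\psi(t):=\phi(t^2)$ is convex too. Distinguishing $b\le\epsilon$ and $b>\epsilon$ we see that
\begin{equation}\label{eq:phi}
b\le\epsilon+\phi(b)\log(e+1/\epsilon),\qquad b\ge0,\ \epsilon>0.
\end{equation}

\begin{lemma}\label{lem:Lambda}
Let $\beta_m=\beta_m(x):=2^mx^*_{4^m}$ for $m\in\N$.
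\begin{enumerate}
\item $\norm x_\Lambda\simeq\norm\beta_{\ell^\psi}\simeq\norm{(2^{-m}\sum_{j\le4^m}x_j^*)_{m\in\N}}_{\ell^\psi}$, and the last expression is a subadditive symmetric gauge.
\item If $x,y$ have disjoint supports, then $\norm{x+y}_\Lambda^2\le\norm x_\Lambda^2+\norm y_\Lambda^2$.
\item $\sup_\lambda\lambda\cN_\lambda(x)^{1/2}+\sup_{r>2}\Gamma_r^{-1/2}\norm x_{\ell^r}+\norm x_{\ell^\Theta}\lesssim\norm x_\Lambda\le\norm x_{\ell^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The quantity $\norm x_\Lambda^2$ is the Luxemburg norm of $\lambda^2\cN_\lambda(x)$ in $L^\phi(d\lambda/\lambda)$. This gives (2) and, since $\phi(b)\le b$, the last inequality in (3). It also gives $\norm x_\Lambda^2\simeq\norm b_{\ell^\phi}$ with $b_i:=4^i\cN_{2^i}(x)$, $i\in\Z$.

If $2^i\le x^*_{4^m}<2^{i+1}$, then $4^m\le\cN_{2^i}(x)$, so the sum of $\beta_m^2$ over all such $m$ is at most $6b_i$. If $4^m\le\cN_{2^i}(x)<4^{m+1}$, then $2^i\le x^*_{4^m}$, so the sum of $b_i$ over all such $i$ is at most $6\beta_m^2$. By superadditivity, $\norm b_{\ell^\phi}\simeq\norm\beta_{\ell^\psi}^2$. The remainder of (1) follows from
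\[
\beta_m\le2^{-m}\sum_{j\le4^m}x_j^*\le3\sum_{l\le m}2^{l-m}\beta_l
\]
and the subadditivity of $x\mapsto\sum_{j\le n}x_j^*$.

For (3), suppose that $\sum_m\phi(\beta_m^2)\le1$. Then $\beta_m\le2$, and hence $\lambda^2\cN_\lambda(x)\le16$. It suffices to consider $2<r\le3$, and then \eqref{eq:phi} with $\epsilon=r-2$ gives
\[
\norm x_{\ell^r}^r\le3\sum_m2^{-m(r-2)}\beta_m^r\le6\sum_m2^{-m(r-2)}\beta_m^2\lesssim\Gamma_r.
\]
Finally, $x^*_{4^m}\le2^{1-m}$, so \eqref{eq:phi} with $\epsilon=(1+m)^{-2}$ gives
\[
\sum_j\Theta(x_j^*)\le3\sum_m4^m\Theta(x^*_{4^m})\lesssim\sum_m\frac{\beta_m^2}{\log(e+m)}\lesssim1.\qedhere
\]
\end{proof}
By part (3), Corollary~\ref{cor:two} is a consequence of Theorem~\ref{thm:two}.

\subsection{Reduction to bounded martingales with small steps}
For $k\in\N$ and $\epsilon>0$ let $V^E_{k,\epsilon}(f)$ be the supremum of $\norm{(\norm{f_{t_j}-f_{s_j}})_j}_E$ over all families of at most $k$ disjoint intervals $(s_j,t_j]$ with $\norm{f_{t_j}-f_{s_j}}\ge\epsilon$.

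\begin{lemma}\label{lem:reduction}
Let $\rho\ge2$, $E=E_\rho$, and $K\ge1$. Suppose that for all $k,\epsilon$ there is $\delta>0$ such that $\E V^E_{k,\epsilon}(f)\le K$ for all finite $B$-valued martingales with $f_\star\le1$ and $\max_n\norm{df_n}\le\delta$. Then all $B$-valued martingales satisfy
\begin{gather*}
\norm{V^E(f)}_{L^p}\lesssim p^{1/\rho}K\norm{f_\star}_{L^p},\qquad1\le p<\infty,\\
\norm{V^E(f)}_{L^{1,\infty}}\lesssim K\sup_t\norm{f_t}_{L^1(B)}.
\end{gather*}
\end{lemma}
\begin{proof}
The arguments are standard, but we need to follow the constants. By Lemma~\ref{lem:Lambda}, $V^E$ is equivalent to a seminorm, and $V^E(f)\lesssim\sum_n\norm{df_n}$. Splitting the underlying space into sets of finite measure from the smallest $\sigma$-algebra and approximating, we may assume that $f$ is a finite martingale.

\emph{Step 1: $\E V^E(f)\le K$ if $f_\star\le1$.} Choose $k,\epsilon$ with $V^E(f)=V^E_{k,\epsilon}(f)$. Insert additional $\sigma$-algebras so that at each step every atom splits into at most two. A step then leads from a point $x$ to one of two points $y,z$ with $x\in[y,z]$. Choose a finite subset of this segment that contains $x,y,z$ and has gaps at most $\delta$. Replace the step by the nearest-neighbor martingale walk on this set, stopped at $\{y,z\}$. The walk ends almost surely, at $y$ or $z$ with the original probabilities. Concatenating the walks, we obtain a martingale in the unit ball with steps at most $\delta$ whose path contains a copy of the path of $f$ as a subsequence. Apply the hypothesis to its truncations and use monotone convergence.

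\emph{Step 2: $p=1$.} We may assume $f_0=0$. The Davis decomposition \cite[Section 3.4]{HNVW16} writes $f=g+h$ with martingales starting at $0$ such that $\E\sum_n\norm{dh_n}\lesssim\E f_\star$ and $\norm{dg_n}\le4\max_{m<n}\norm{df_m}$. Hence $\norm{g_n}\le D_{n-1}$ for an adapted increasing sequence $D$ with $\E D_N\lesssim\E f_\star$. Let $\sigma_i:=\min(\{n:D_n>2^i\}\cup\{N\})$. Then $g_n=\sum_{i\in\Z}(g_{n\wedge\sigma_{i+1}}-g_{n\wedge\sigma_i})$. The $i$-th summand is bounded by $2^{i+2}$ and vanishes outside the $\cF_{\sigma_i}$-measurable event $\{D_{\sigma_i}>2^i\}$. Step 1, applied on these events, gives
\[
\E V^E(g)\lesssim K\sum_i2^i\,\PP(D_N>2^i)\lesssim K\E f_\star.
\]
This settles $p=1$. Applying that case on atoms we get, for every stopping time $\tau\le N$,
\begin{equation}\label{eq:cond}
\E\big(f_\star+V^E(f_\tau,\dots,f_N)\bigm|\cF_\tau\big)\lesssim K\E(f_\star\mid\cF_\tau).
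\end{equation}

\emph{Step 3: $p>1$.} Let $Y_n:=V^E(f_0,\dots,f_n)$. In any partition at most one interval $(t_{j-1},t_j]$ contains $\tau$. Hence, using Lemma~\ref{lem:Lambda}(2) if $\rho=2$, we have for $\tau\ge1$
\begin{equation}\label{eq:split}
Y_N^\rho\le Y_{\tau-1}^\rho+\big(2f_\star+V^E(f_\tau,\dots,f_N)\big)^\rho.
\end{equation}
In particular $\E(Y_N-Y_{n-1}\mid\cF_n)\le CK\E(f_\star\mid\cF_n)$. Garsia's lemma \cite{Gar73} converts this into $\norm{Y_N}_{L^p}\le CKp\norm{f_\star}_{L^p}$, which suffices for $p\le2$.

For $p\ge2$ let $F:=\max_n\E(f_\star\mid\cF_n)$, so that $\norm F_{L^p}\le2\norm{f_\star}_{L^p}$. Use \eqref{eq:split} and \eqref{eq:cond} at the first time when $Y$ exceeds $u$. Chebyshev's inequality gives
\[
\PP\big(Y_N>(1+1/p)^{1/\rho}u,\ F\le\gamma u\big)\le CK\gamma p^{1/\rho}\,\PP(Y_N>u).
\]
Take $\gamma^{-1}=2eCKp^{1/\rho}$ and integrate against $pu^{p-1}du$. Since $(1+1/p)^{p/\rho}\le e$, we obtain $\E Y_N^p\le2e\gamma^{-p}\E F^p$.

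\emph{Step 4: weak type.} Let $\E\norm{f_N}=1$. Gundy's decomposition \cite[Section 3.4]{HNVW16} at height $u/K$ splits $f$ into three martingales. The first vanishes outside an event of probability $O(K/u)$. The second has $\ell^1$-variation of expectation $O(1)$. The third, $g$, has $\E\norm{g_N}^2\lesssim u/K$. The case $p=2$ applied to $g$ now yields $\PP(V^E(f)>u)\lesssim K/u$.
\end{proof}

\subsection{Clocks}
Martingale cotype provides a substitute for the predictable quadratic variation. The function $U$ below comes from Pisier's renorming theorem \cite{Pis75}, and the last two estimates are instances of Lenglart's domination argument \cite{Len77}. For a sequence $(\alpha_n)$ and a set $I$ of times we write $\alpha(I):=\sum_{n\in I}\alpha_n$.

\begin{lemma}\label{lem:clock}
Let $B$ have martingale cotype $\rho$. Every finite $B$-valued martingale $f$ has a \emph{clock}: a predictable sequence $\alpha_n\ge0$ with $\E\sum_{n=1}^N\alpha_n\le A_{\rho,B}^\rho\E\norm{f_N}^\rho$ such that for all stopping times $\sigma\le\tau\le N$, with $I=(\sigma,\tau]$, and all $u,a>0$,
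\begin{align}
\PP(\norm{f_\tau-f_\sigma}\ge u,\ \alpha(I)\le a\mid\cF_\sigma)&\le u^{-\rho}\,\E(\min(a,\alpha(I))\mid\cF_\sigma),\label{eq:len1}\\
\E(\norm{f_\tau-f_\sigma}\mid\cF_\sigma)&\le3\,\E(\alpha(I)^{1/\rho}\mid\cF_\sigma).\label{eq:len2}
\end{align}
\end{lemma}
\begin{proof}
Let $U(x)$ be the infimum of $A_{\rho,B}^\rho\E\norm{g_M}^\rho-\sum_{n=1}^M\E\norm{dg_n}^\rho$ over all finite martingales $(g_n)_{n=0}^M$ with $g_0=x$. Then $0\le U(x)\le A_{\rho,B}^\rho\norm x^\rho$. Concatenating martingales shows that $U(x)+\E\norm d^\rho\le\E U(x+d)$ for every simple random vector $d$ with mean zero. Put $\alpha_n:=\E(U(f_n)\mid\cF_{n-1})-U(f_{n-1})\ge0$. The bound for $\E\sum_n\alpha_n$ is clear, and by optional stopping
\[
\E(\norm{f_\tau-f_\sigma}^\rho\mid\cF_\sigma)\le\E(U(f_\tau)-U(f_\sigma)\mid\cF_\sigma)=\E(\alpha(I)\mid\cF_\sigma).
\]
The largest $n\in[\sigma,\tau]$ with $\alpha((\sigma,n])\le a$ is a stopping time, since $\alpha$ is predictable. Using it in place of $\tau$ we get \eqref{eq:len1}. To obtain \eqref{eq:len2}, take $a=u^\rho$, add $\PP(\alpha(I)>u^\rho\mid\cF_\sigma)$ to both sides, and integrate in $u$. The resulting constant is $2+1/(\rho-1)$.
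\end{proof}

\subsection{Stopping intervals}
We use the usual greedy stopping times, as in \cite{PX88,Bou89,MSZ20}. Let $f$ be a finite martingale with steps at most $\delta$, and let $\lambda\ge\delta$. Put $\tau_0:=0$ and
\[
\tau_j:=\min\big(\{n>\tau_{j-1}:\norm{f_n-f_{\tau_{j-1}}}\ge\lambda\}\cup\{N\}\big).
\]
To the \emph{label} $I=(\lambda,j)$, $1\le j\le N$, we attach the \emph{scale} $\lambda_I:=\lambda$ and the stopping times $s_I:=\tau_{j-1}$ and $t_I:=\tau_j$. The letter $I$ also denotes the random, possibly empty, interval $(s_I,t_I]$, and $\Delta_Ig:=g_{t_I}-g_{s_I}$ for any process $g$. The intervals of one scale partition $(0,N]$. We call $I$ \emph{complete} if $\norm{\Delta_If}\ge\lambda_I$; this is the case whenever $t_I<N$. By construction,
\begin{equation}\label{eq:osc}
\norm{f_m-f_{s_I}}<2\lambda_I\quad\text{and}\quad\norm{f_m-f_n}<3\lambda_I\qquad\text{for }s_I\le n\le m\le t_I.
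\end{equation}
Moreover,
\begin{equation}\label{eq:contain}
\norm{f_t-f_s}\ge4\lambda\implies(s,t]\text{ contains a complete interval of scale }\lambda.
\end{equation}
Indeed, if $I$ has scale $\lambda$ and $s_I\le s<t_I$, then \eqref{eq:osc} gives $t>t_I$ and $\norm{f_t-f_{t_I}}>\lambda$. So the next interval is complete and ends by time $t$.

\section{Endpoint L\'epingle inequality in cotype $2$}
\subsection{The upper bound}
We verify the hypothesis of Lemma~\ref{lem:reduction} with $K\simeq A:=A_{2,B}$. Given $k,\epsilon$, let $l_0:=\lceil8\log(e+k)\rceil$ and $\delta:=\epsilon/(16l_0)$. Let $f$ be a finite martingale with $f_\star\le1$ and steps at most $\delta$, let $\alpha$ be its clock, and put $T:=\alpha((0,N])$. In this subsection $\lambda$ ranges over the powers of $2$ in $[\epsilon/8,1]$ and $l$ over the integers in $[2,l_0]$.

An interval $I$ of scale $\lambda$ is \emph{$l$-fast} if it is complete and $\alpha(I)\le\lambda^2/(128l)$. Let $n_\lambda$ and $n_{\lambda,l}$ count the complete and the $l$-fast intervals of scale $\lambda$.

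\begin{lemma}\label{lem:fast}
There is a random variable $Z\ge\max(1,T)$ with $\E Z\lesssim A^2$ such that $\lambda^2n_{\lambda,l}\le e^{-l/8}Z$ for all $\lambda$ and $l$.
\end{lemma}
\begin{proof}
We first show, by the familiar chaining argument for exit times (compare \cite{BB89}), that
\begin{equation}\label{eq:fast}
\PP(I\text{ is $l$-fast}\mid\cF_{s_I})\le e^{-l/2}.
\end{equation}
Let $h:=\lambda_I/(2l)\ge\delta$, and let $J_1,\dots,J_l$ be the first $l$ stopping intervals of scale $h$ when the construction is started at $s_I$. By \eqref{eq:osc}, $\norm{f_n-f_{s_I}}<\lambda_I$ for $s_I\le n\le t_{J_l}$. So if $I$ is complete, then all $J_i$ are complete and contained in $I$. From \eqref{eq:len1} with $u=h$ and $a=h^2/4$ we get
\[
\E\big(\one_{J_i\text{ complete}}\,e^{-16\alpha(J_i)/h^2}\bigm|\cF_{s_{J_i}}\big)\le\tfrac14+e^{-4}\le e^{-1}.
\]
Hence $\E(\one_{I\text{ complete}}\,e^{-16\alpha(I)/h^2}\mid\cF_{s_I})\le e^{-l}$. If $I$ is $l$-fast, then $16\alpha(I)/h^2\le l/2$, and \eqref{eq:fast} follows.

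Now consider the sum of martingale differences
\[
M_{\lambda,l}:=\sum_{\lambda_I=\lambda}\big(\one_{I\text{ is $l$-fast}}-\PP(I\text{ is $l$-fast}\mid\cF_{s_I})\big).
\]
At most $n_\lambda+1$ intervals of scale $\lambda$ have $s_I<N$, and $\lambda^2\E n_\lambda\le A^2$ by \eqref{eq:cotype}. Therefore
\begin{equation}\label{eq:count}
n_{\lambda,l}\le e^{-l/2}(n_\lambda+1)+\abs{M_{\lambda,l}},\qquad\E M_{\lambda,l}^2\le2e^{-l/2}A^2\lambda^{-2}.
\end{equation}
It follows that $Z_0:=1+T+\sum_{\lambda,l}e^{l/8}\lambda^2\abs{M_{\lambda,l}}$ has expectation $O(A^2)$. Since $n_\lambda\le n_{\lambda,2}+256T/\lambda^2$, the first inequality in \eqref{eq:count} with $l=2$ gives $\lambda^2(n_\lambda+1)\lesssim Z_0$. The same inequality for general $l$ then shows that $Z=CZ_0$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Fix a point of the probability space and at most $k$ disjoint intervals, ordered so that the increments of $f$ have norms $x_1\ge x_2\ge\dots\ge\epsilon$. For each $m$ with $\beta_m=\beta_m(x)>0$ let $S_m$ be the union of the intervals with indices $4^{m-1}<j\le4^m$. Choose $\lambda$ with $4\lambda\le x_{4^m}<8\lambda$. By \eqref{eq:contain}, $S_m$ contains at least $4^m/2$ complete intervals of scale $\lambda$. At most $128l\alpha(S_m)/\lambda^2$ of them fail to be $l$-fast. Thus
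\[
\beta_m^2\le64\cdot4^m\lambda^2\le128\big(128l\,\alpha(S_m)+e^{-l/8}Z\big).
\]
Put $b_m:=\beta_m^2/(256Z)$, so that $2b_m\le128l\,\alpha(S_m)/Z+e^{-l/8}$. If $b_m\ge4^{-m}$, we may take $l=\lceil8\log(e+1/b_m)\rceil$, because $4^m\le k$. This gives $\phi(b_m)\lesssim\alpha(S_m)/Z$. Otherwise $\phi(b_m)\le4^{-m}$.

The sets $S_m$ are disjoint and $T\le Z$, so $\sum_m\phi(b_m)\lesssim1$. By Lemma~\ref{lem:Lambda}(1) we conclude that $V^\Lambda_{k,\epsilon}(f)\lesssim Z^{1/2}$. Lemma~\ref{lem:reduction} finishes the proof.
\end{proof}

\subsection{Optimality}
Theorem~\ref{thm:sharp} rests on the fact that every sequence with small $\Lambda$ norm is dominated by increments of Brownian motion.

\begin{lemma}\label{lem:brownian}
For every $x\ne0$ there is a real martingale $f$ with $f_0=0$ and $f_\star\le1$ such that, for every symmetric gauge $E$,
\[
\PP\big(V^E(f)\ge c\norm x_E/\norm x_\Lambda\big)\ge1/2.
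\]
\end{lemma}
\begin{proof}
Let $\kappa>0$ be a small absolute constant. Normalize $\norm{\beta(x)}_{\ell^\psi}^2=\kappa$, so that $\norm x_\Lambda\simeq1$ and $\sum_m\phi(\beta_m^2)\le\kappa$. Let $T_m$ be the least power of $2$ that is at least $\sup_l2^{-\abs{m-l}}\phi(\beta_l^2)$. Then $\sum_mT_m\le6\kappa$ and $T_{m+1}\le2T_m$, and \eqref{eq:phi} gives $\beta_m^2\lesssim T_m\log(1/T_m)$. In particular the lengths $d_m:=4^{-m}T_m$ are strictly decreasing powers of $2$.

Let $\mathsf B$ be a Brownian motion on $[0,1]$. For a dyadic interval $D$ with halves $D_\pm$ put $\gamma_D:=\abs D^{-1/2}(\Delta_{D_+}\mathsf B-\Delta_{D_-}\mathsf B)$. These are independent standard Gaussian variables. For $m=0,1,\dots$, as long as $\beta_m>0$, we try to select the leftmost $3\cdot4^m$ dyadic intervals $D$ of length $d_m$ that are disjoint from those selected before and satisfy $\gamma_D^2\ge\frac14\log(1/T_m)$.

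The earlier selections depend only on the variables $\gamma_D$ with $\abs D>d_m$, and they cover length at most $18\kappa\le1/2$. So there are at least $1/(2d_m)$ candidates. They pass the test independently, each with probability at least $T_m^{1/2}$ if $\kappa$ is small. The conditional mean of the number that pass is at least $4^mT_m^{-1/2}/2\ge6\cdot4^m$. By Chebyshev's inequality, stage $m$ fails with probability at most $8\cdot4^{-m}T_m^{1/2}$. Hence all stages succeed with probability at least $3/4$.

On one half of each interval selected at stage $m$, the increment of $\mathsf B$ has absolute value at least $\frac14(d_m\log(1/T_m))^{1/2}\gtrsim x^*_{4^m}$. We assign these halves to the indices $4^m\le j<4^{m+1}$. Finally, $\PP(\max\abs{\mathsf B}\ge2)\le1/4$. So we can take for $f$ the process $\mathsf B/2$, stopped at $\pm1$ and sampled on a sufficiently fine dyadic grid.
\end{proof}

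\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The first claim is immediate from Lemma~\ref{lem:brownian}. For the second we need $x$ with $\norm x_{\ell^\rho}\gtrsim\Gamma_\rho^{1/2}\norm x_\Lambda$. If $\rho\ge3$, a unit vector will do. Otherwise let $k:=\lceil\rho/(\rho-2)\rceil$ and $x_j:=j^{-1/2}\one_{j<4^k}$. Then $\norm x_\Lambda^2\simeq k/\log k$ and $\norm x_{\ell^\rho}\gtrsim k^{1/\rho}\simeq k^{1/2}$, as required.

Run the martingale from Lemma~\ref{lem:brownian}. From its final position $y$ make one more step: to $0$ with probability $1-\abs y/2$, and otherwise to $2\operatorname{sgn}y$, where the process stays. After a return to $0$ start an independent copy, and repeat up to $n=\lceil p\rceil$ times. The resulting martingale is bounded by $2$, and with probability at least $4^{-n}$ its $\rho$-variation is at least $cn^{1/\rho}\Gamma_\rho^{1/2}$. Since $4^{-n/p}\ge1/16$, the claim follows after dividing by $2$.
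\end{proof}

\section{Endpoint L\'epingle inequality in cotype $\rho>2$}
In this section we prove Theorem~\ref{thm:main}. Write $A:=A_{\rho,B}$ and $\Gamma:=\Gamma_\rho$. Given $k,\epsilon$, let $\delta:=\epsilon/64$, and let $f$ be a finite martingale with $f_\star\le1$ and steps at most $\delta$. The scales $\lambda,\mu$ now range over the powers of $16$ in $[\delta,1]$, and $I,J$ range over the labels with these scales.

\subsection{Records}
The \emph{weight} of $I$ is $w_I:=\lambda_I^\rho$. We define \emph{records} recursively, starting from the smallest scale: $I$ is a record if it is complete and the records $J\subseteq I$ with $\lambda_J<\lambda_I$ have total weight at most $w_I$. Let $\xi_I$ be the indicator of the event that $I$ is a record. By induction on the scale, $\xi_I$ is $\cF_{t_I}$-measurable. Put
\[
W:=\sum_Iw_I\xi_I.
\]
A complete interval $I$, whether or not it is a record, contains records of total weight at least $w_I$. An increment of norm at least $\epsilon$ has norm in $[4\lambda,64\lambda)$ for some scale $\lambda$. Hence \eqref{eq:contain} gives
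\begin{equation}\label{eq:VW}
V^\rho_{k,\epsilon}(f)\le64\,W^{1/\rho}.
\end{equation}

If $[s_J,t_J]$ meets $[s_I,t_I]$ and $J\not\subseteq I$, then $J$ contains $s_I$ or $t_I+1$. This happens for at most two intervals $J$ of each scale. So every record $I$ satisfies the packing condition
\begin{equation}\label{eq:packing}
\sum_{J:\ \lambda_J<\lambda_I,\ s_J\le t_I,\ t_J\ge s_I}w_J\xi_J\le2w_I.
\end{equation}
This leads to a pathwise inequality of Kolmogorov type.

\begin{lemma}\label{lem:kolm}
Fix a point of the probability space. Let $\cR$ be a family of records with total weight $w(\cR)$. Let $\nu:\cR\to[0,\infty)$ have sum at most $\nu_0$ over every pairwise disjoint subfamily. Then
\[
\sum_{I\in\cR}\lambda_I^{\rho-1}\nu(I)^{1/\rho}\le4\,w(\cR)^{1-1/\rho}\nu_0^{1/\rho}.
\]
\end{lemma}
\begin{proof}
Let $\cR_u:=\{I\in\cR:\nu(I)>u^\rho w_I\}$. Select a disjoint subfamily of $\cR_u$ greedily, from large scales to small ones. Every unselected member meets a selected one of larger scale, so \eqref{eq:packing} gives $w(\cR_u)\le3\nu_0u^{-\rho}$. The sum in question equals
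\[
\int_0^\infty w(\cR_u)\,du\le\int_0^\infty\min(w(\cR),3\nu_0u^{-\rho})\,du=\frac\rho{\rho-1}\,w(\cR)^{1-1/\rho}(3\nu_0)^{1/\rho}.\qedhere
\]
\end{proof}

\subsection{Announcing the records}
We use a progressive enlargement of the filtration, in the spirit of \cite{Jeu80}. Fix a deterministic set $S$ of labels. For a power $\lambda$ of $16$ let
\[
\cG^\lambda_n:=\cF_n\vee\sigma\big(\xi_I\one_{s_I<n}:I\in S,\ \lambda_I<\lambda\big),\qquad f^\lambda_n:=\E(f_N\mid\cG_n^\lambda).
\]
Each $(\cG_n^\lambda)_n$ is a filtration. The largest one is $\cG:=\cG^{16}$, and we write $\tilde f:=f^{16}$. For every label $I$, in $S$ or not, define the scalar martingale
\[
P^I_n:=\E(\xi_I\mid\cG_n^{\lambda_I}).
\]

\begin{lemma}\label{lem:drift}
We have $\norm{f_n^\lambda-f_n}\le3\lambda/16$ for every power $\lambda$ of $16$. Moreover, for every scale $\lambda$,
\[
f_n^{16\lambda}-f_n^\lambda=\sum_{I\in S:\ \lambda_I=\lambda}\one_{n\in I}\,(\xi_I-P_n^I)\,v_n^I,
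\]
where the $v_n^I$ are $\cG_n^\lambda$-measurable vectors with $\norm{v_n^I}\le6\lambda$.
\end{lemma}
\begin{proof}
Consider $\tau:=\max(\{n\}\cup\{t_I:\lambda_I<\lambda,\ s_I<n\})$. This is a stopping time of $\cF$, and $\cG_n^\lambda\subseteq\cF_\tau$. Hence $f_n^\lambda-f_n=\E(f_\tau-f_n\mid\cG_n^\lambda)$, and the first claim follows from \eqref{eq:osc}.

On an atom of $\cG_n^\lambda$ there is at most one label $I$ of scale $\lambda$ with $n\in I$, and it is the same throughout the atom. For the other labels $I'$ of that scale, $\xi_{I'}\one_{s_{I'}<n}$ is constant on the atom. So the atom either remains an atom of $\cG_n^{16\lambda}$, in which case we put $v_n^I=0$, or $I\in S$ and it splits according to the value of $\xi_I$. In the second case let $x_0,x_1$ be the two values of $f_n^{16\lambda}$. Then $f_n^\lambda=(1-P_n^I)x_0+P_n^Ix_1$, and we take $v_n^I:=x_1-x_0$. By the first claim, both $x_0$ and $x_1$ are within $3\lambda$ of $f_n$.
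\end{proof}

For $\lambda_J<\lambda_I$ define the interaction term
\[
e_S(I,J):=\lambda_I\lambda_J^{\rho-1}\,\E\big(\xi_J\one_{s_J\in I}\abs{\Delta_JP^I}\big).
\]

\begin{lemma}\label{lem:key}
With $W_S:=\sum_{J\in S}w_J\xi_J$ we have
\[
\E W_S\le CA(\E W_S)^{1-1/\rho}+8\sum_{I,J\in S:\ \lambda_J<\lambda_I}e_S(I,J).
\]
\end{lemma}
\begin{proof}
Let $J\in S$. Choose an $\cF_{t_J}$-measurable $B^*$-valued function $g_J$ with $\norm{g_J}\le\xi_J$ and $g_J(\Delta_Jf)=\xi_J\norm{\Delta_Jf}$. Both $\E g_J(f_{t_J})$ and $\E g_J(\tilde f_{t_J})$ equal $\E g_J(f_N)$. Therefore
\begin{equation}\label{eq:identity}
\lambda_J\E\xi_J\le\E g_J(\Delta_Jf)=\E g_J(\Delta_J\tilde f)+\E g_J(\tilde f_{s_J}-f_{s_J}).
\end{equation}
Telescoping Lemma~\ref{lem:drift} over the scales $\lambda\ge\lambda_J$ gives
\[
\tilde f_{s_J}-f_{s_J}=(f^{\lambda_J}_{s_J}-f_{s_J})+\sum_{I\in S:\ \lambda_I>\lambda_J}\one_{s_J\in I}(\xi_I-P^I_{s_J})v^I_{s_J}.
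\]
The scale $\lambda_J$ contributes nothing to the sum: an interval $I$ of this scale that contains $s_J$ ends at $s_J$, and then $P^I_{s_J}=\xi_I$. The function $\one_{s_J\in I}\,g_J(v^I_{s_J})$ is $\cG^{\lambda_I}_{t_J}$-measurable, so after pairing with $g_J$ and taking expectations we may replace $\xi_I$ by $P^I_{t_J}$. Hence
\[
\E g_J(\tilde f_{s_J}-f_{s_J})\le\tfrac3{16}\lambda_J\E\xi_J+6\lambda_J^{1-\rho}\sum_{I\in S:\ \lambda_I>\lambda_J}e_S(I,J).
\]
We insert this in \eqref{eq:identity}, multiply by $\lambda_J^{\rho-1}$, and sum over $J\in S$. It remains to prove that
\begin{equation}\label{eq:mainterm}
\sum_{J\in S}\lambda_J^{\rho-1}\E\big(\xi_J\norm{\Delta_J\tilde f}\big)\lesssim A(\E W_S)^{1-1/\rho}.
\end{equation}

Let $\tilde\alpha$ be a clock of the $\cG$-martingale $\tilde f$, and let $\nu_n:=\tilde\alpha_n+\norm{d\tilde f_n}^\rho$. Since $\norm{\tilde f_N}\le1$, we have $\E\sum_n\nu_n\le2A^\rho$. For $J\in S$ the indicator $\xi_J$ is $\cG_\sigma$-measurable, where $\sigma:=\min(s_J+1,t_J)$. Separating the first step of $J$ and applying \eqref{eq:len2} on $(\sigma,t_J]$, we get
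\[
\E\big(\xi_J\norm{\Delta_J\tilde f}\big)\le4\,\E\big(\xi_J\nu(J)^{1/\rho}\big).
\]
By Lemma~\ref{lem:kolm}, the left-hand side of \eqref{eq:mainterm} is at most $16\,\E\big(W_S^{1-1/\rho}(\sum_n\nu_n)^{1/\rho}\big)$. H\"older's inequality gives \eqref{eq:mainterm}.
\end{proof}

\subsection{Interaction between scales}
The interaction terms involve only scalar martingales. Orthogonality and the Cauchy--Schwarz inequality bound their sum by $C\frac\rho{\rho-2}\E W$, which would be enough for a finite constant in Theorem~\ref{thm:main}. The sharp constant comes from an entropy estimate and the scalar case of Corollary~\ref{cor:two}.

\begin{proposition}\label{prop:interaction}
For every $S$ we have $\sum_{\lambda_J<\lambda_I}e_S(I,J)\lesssim\Gamma\,\E W$, where the sum runs over all labels.
\end{proposition}
\begin{proof}
Let $\theta:=((\rho-2)/\rho)^2$, so that $\log(1+1/\theta)\le2\Gamma$. Fix $I$ with $q:=\E\xi_I>0$; the other labels have $P^I=0$. Write $\lambda:=\lambda_I$, $P:=P^I$, $\cH:=\cG^\lambda$, and
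\[
X_n:=P_n+\theta,\qquad Z_n:=\log X_n,\qquad\Psi(z):=z-1+e^{-z}.
\]
For stopping times $\sigma\le\tau$ let
\[
D(\sigma,\tau):=X_\tau\Psi(Z_\tau-Z_\sigma)=X_\tau\log(X_\tau/X_\sigma)-(X_\tau-X_\sigma)\ge0.
\]
Since $X$ is an $\cH$-martingale, $\E D(\sigma,\tau)=\E X_\tau\log(X_\tau/\theta)-\E X_\sigma\log(X_\sigma/\theta)$. Also $X_0\ge\theta$ and $X_N=\xi_I+\theta$. Hence every increasing sequence of stopping times satisfies
\begin{equation}\label{eq:entropy}
\sum_j\E D(\tau_{j-1},\tau_j)\le q(1+\theta)\log(1+1/\theta)\lesssim q\Gamma.
\end{equation}
Let $D^I_J:=D(s_J,t_J)$ and $z:=\Delta_JZ$. From $\Psi(z)\ge\frac12z^2\min(1,e^{-z})$ we get $D_J^I\ge\theta z^2/2$. Therefore
\begin{equation}\label{eq:three}
\abs{\Delta_JP}=X_{t_J}\abs{z-\Psi(z)}\le D^I_J+(2\theta D^I_J)^{1/2}+P_{t_J}\abs{\Delta_JZ}.
\end{equation}
We estimate the contributions of these three terms in turn.

\emph{First term.} Apply \eqref{eq:entropy} to the intervals $J$ of each scale $\mu<\lambda$. The contribution is $\lesssim\sum_{\mu<\lambda}\lambda\mu^{\rho-1}q\Gamma\lesssim\Gamma w_I\E\xi_I$, and the sum of this over $I$ is $\Gamma\,\E W$.

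\emph{Second term.} Here we sum over $I$ and $J$ together. Let $a_\lambda:=\sum_{\lambda_I=\lambda}w_I\E\xi_I$. The time $s_J$ lies in at most one interval of scale $\lambda$. By the Cauchy--Schwarz inequality and \eqref{eq:entropy}, the pairs with $\lambda_I=\lambda$ and $\lambda_J=\mu$ contribute
\[
\lesssim\lambda\mu^{\rho-1}\theta^{1/2}\Big(\sum_{\lambda_J=\mu}\E\xi_J\Big)^{1/2}\Big(\Gamma\sum_{\lambda_I=\lambda}\E\xi_I\Big)^{1/2}=(\theta\Gamma)^{1/2}\Big(\frac\mu\lambda\Big)^{\rho/2-1}(a_\lambda a_\mu)^{1/2}.
\]
As $\rho>2$, we have $\sum_{m\ge1}16^{-m(\rho/2-1)}\le1/(\rho-2)\le\theta^{-1/2}$. So the sum over $\mu<\lambda$ is $\lesssim\Gamma^{1/2}\sum_\lambda a_\lambda=\Gamma^{1/2}\E W$.

\emph{Third term.} Fix $I$ again and let $\QQ:=\PP(\,\cdot\mid\xi_I=1)$. Let $\cR$ be the random family of records $J$ with $\lambda_J<\lambda$ and $s_J\in I$. Since $\xi_J\one_{s_J\in I}\abs{\Delta_JZ}$ is $\cH_{t_J}$-measurable, the contribution of $I$ equals
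\begin{equation}\label{eq:third}
\lambda q\,\E_\QQ\sum_{J\in\cR}\lambda_J^{\rho-1}\abs{\Delta_JZ}.
\end{equation}
We claim that $Z=M+R$, where $M$ is an $\cH$-martingale under $\QQ$ and
\begin{equation}\label{eq:MR}
\E_\QQ M_N^2\lesssim\Gamma,\qquad\E_\QQ\sum_n\abs{dR_n}\lesssim\Gamma.
\end{equation}
Write $z_n:=dZ_n$. The density of $\QQ$ on $\cH_n$ is $P_n/q\le X_n/q$, and $\min(\abs z,z^2)\lesssim\Psi(z)$. So \eqref{eq:entropy} gives $\E_\QQ\sum_n\min(\abs{z_n},z_n^2)\lesssim\Gamma$. Next, $x\log(x+\theta)$ is convex on $[0,1]$, so $\QQ$-almost surely
\[
\E_\QQ(Z_n\mid\cH_{n-1})=P_{n-1}^{-1}\,\E\big(P_n\log(P_n+\theta)\bigm|\cH_{n-1}\big)\ge Z_{n-1}.
\]
Thus $\E_\QQ\sum_n\abs{\E_\QQ(z_n\mid\cH_{n-1})}=\E_\QQ(Z_N-Z_0)\le2\Gamma$. Let $z_n':=z_n\one_{\abs{z_n}\le1}$ and $z_n'':=z_n-z_n'$. Define $M_0:=0$ and $dM_n:=z_n'-\E_\QQ(z_n'\mid\cH_{n-1})$. Then
\[
dR_n=z_n''-\E_\QQ(z_n''\mid\cH_{n-1})+\E_\QQ(z_n\mid\cH_{n-1}),
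\]
and \eqref{eq:MR} follows.

Under $\QQ$ the interval $I$ is a record, so $w(\cR)\le2\lambda^\rho$ by \eqref{eq:packing}. Apply Lemma~\ref{lem:kolm} with $\nu(J)=\abs{\Delta_JM}^\rho$, and estimate the increments of $R$ one scale at a time. This gives
\[
\sum_{J\in\cR}\lambda_J^{\rho-1}\abs{\Delta_JZ}\lesssim\lambda^{\rho-1}\Big(V^\rho(M)+\sum_n\abs{dR_n}\Big).
\]
By Corollary~\ref{cor:two} for $B=\R$ and Doob's inequality, $\E_\QQ V^\rho(M)\lesssim\Gamma^{1/2}(\E_\QQ M_N^2)^{1/2}\lesssim\Gamma$. So \eqref{eq:third} is $\lesssim\Gamma w_I\E\xi_I$, and summing over $I$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The number $e_S(I,J)$ does not change when $I$ or $J$ is added to or removed from $S$. For $I$ this holds because $\cG^{\lambda_I}$ involves only labels of smaller scale. For $J$, note that $e_S(I,J)$ involves $P^I$ only at the times $s_J$ and $t_J$. On $\{s_J=n\}$ the generator $\xi_J\one_{s_J<n}$ vanishes, and on $\{t_J=n\}$ it agrees with an $\cF_n$-measurable function. So it does not affect $P^I_n$ on these events.

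Now choose $S$ at random, including each label independently with probability $\eta$. By the preceding remark, $e_S(I,J)$ is independent of the event $\{I,J\in S\}$, which has probability $\eta^2$. Average Lemma~\ref{lem:key} over $S$, using concavity for the first term and Proposition~\ref{prop:interaction} for the second. We obtain
\[
\eta\,\E W\le CA(\eta\,\E W)^{1-1/\rho}+C'\eta^2\Gamma\,\E W
\]
with $C'\ge1$. The quantity $\E W$ is finite, so the choice $\eta=1/(2C'\Gamma)$ yields $(\eta\,\E W)^{1/\rho}\le2CA$. By \eqref{eq:VW},
\[
\E V^\rho_{k,\epsilon}(f)\le64(\E W)^{1/\rho}\lesssim\Gamma^{1/2}A,
\]
and Lemma~\ref{lem:reduction} applies.
\end{proof}

\section{Doubly stochastic operators and averages}
We prove Theorem~\ref{thm:appl}. By monotone convergence we may restrict $n$ and $t$ to finite sets. By Lemma~\ref{lem:Lambda}, $V^{E_\rho}$ is equivalent to a seminorm $\mathcal V$ with $\mathcal V\lesssim V^\rho$.

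\subsection{Doubly stochastic operators}
As in \cite{MSZ20}, we use Rota's dilation theorem \cite{Rot62,Sta66}. It provides a measure space $\Omega$, a measure preserving map $\iota:\Omega\to X$, and $\sigma$-finite sub-$\sigma$-algebras $\cG$ and $\cG_0\supseteq\cG_1\supseteq\dotsb$ such that
\[
((Q^*)^nQ^nf)\circ\iota=\E(g_n\mid\cG),\qquad g_n:=\E(f\circ\iota\mid\cG_n).
\]
This identity extends to $L^p(X;B)$ because all operators involved are positive. By Jensen's inequality, $\mathcal V((\E(g_n\mid\cG))_n)\le\E(\mathcal V(g)\mid\cG)$. The sequence $g$ is a martingale in reversed time, and variations are invariant under reversal. Part (1) therefore follows from Theorems~\ref{thm:main} and~\ref{thm:two} and Doob's inequality.

\subsection{Averages}
Let $\E_i$ be the conditional expectation on the dyadic cubes of side $2^i$. Hong and Ma \cite[Theorems 2.3 and 2.4]{HM17} proved that, if $B$ has martingale cotype $\rho$ and $1<p<\infty$, the functions
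\[
\Big(\sum_{i\in\Z}V^\rho(\cA_tf:2^i\le t\le2^{i+1})^\rho\Big)^{1/\rho}\quad\text{and}\quad\Big(\sum_{i\in\Z}\norm{\cA_{2^i}f-\E_if}^\rho\Big)^{1/\rho}
\]
have $L^p$ norm $\lesssim_{p,\rho,B,d}\norm f_{L^p(\R^d;B)}$. For $2^i\le t<2^{i+1}$ write
\[
\cA_tf=(\cA_tf-\cA_{2^i}f)+(\cA_{2^i}f-\E_if)+\E_if.
\]
The $\rho$-variations in $t$ of the first two terms are bounded pointwise by constant multiples of the two functions above. The third term is a reversed martingale, to which Theorem~\ref{thm:main} or Theorem~\ref{thm:two} applies. This proves part (2).

\end{document}
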